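\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bs}{{\bar\sigma}}
\DeclareMathOperator{\wt}{wt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prb}[thm]{Problem}
\newenvironment{prf}{\noindent{\it Proof}\ }{\hfill$\Box$\medskip}
\newenvironment{prfn}[1]{\noindent{\it Proof of #1}\ }{\hfill$\Box$\medskip}

\begin{document}
\title{The Local Limit of the Ising Model on Cubic Maps of High Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the local convergence of cubic maps weighted by the Ising model when the genus is proportional to the number of vertices, at every temperature and in every magnetic field. The limit is an infinite map of the plane, and its law is determined by a linearized loop equation with explicit initial values. In zero field and at low temperature there are two limits, and we show that a large map follows only one of them.
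\end{abstract}

\tableofcontents

\section{Introduction}

Let $\M$ be the set of \emph{Ising maps}: connected cubic ribbon graphs, finite or infinite, with a distinguished half-edge (the root) and a spin $+$ or $-$ at each vertex. Loops and multiple edges are allowed. The set $\M$ is compact in the local topology, in which two maps are close if they agree in a large ball around the root. Fix $\nu_+,\nu_->0$, and give an edge with spins $\sigma,\tau$ the weight $\nu_{\sigma\tau}$, where
\[
\nu_{++}=\nu_+,\qquad \nu_{--}=\nu_-,\qquad \nu_{+-}=\nu_{-+}=1 .
\]
The model is ferromagnetic if $\nu_+\nu_->1$, and the magnetic field vanishes if $\nu_+=\nu_-$. The weight of a finite map is the product of its edge weights. Denote by $Z_{g,n}$ the total weight of the Ising maps of genus $g$ with $2n$ vertices, and by $\m_{g,n}$ one of these maps chosen with probability proportional to its weight. It has $n+2-2g$ faces.

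\begin{prb}\label{problem}
Let $g/n\to\theta\in(0,\frac12)$. Show that $\m_{g,n}$ converges in distribution for the local topology, and find the limit.
\end{prb}

Without spins, this was a conjecture of Benjamini and Curien on the dual triangulations. It was proved by Budzinski and Louf~\cite{BL1}, and the limits are the planar stochastic hyperbolic triangulations~\cite{Cu}. Local limits in high genus are also known for unicellular maps~\cite{ACCR} and for bipartite maps with prescribed face degrees~\cite{BL2,Bu}. With spins, local limits have been constructed in genus zero~\cite{AMS,CT}. Bousquet-M\'elou, Carrance and Louf~\cite{BCL} derived a recursion for $Z_{g,n}$ from the KP hierarchy, and deduced from it an inequality intended as a first step towards Problem~\ref{problem}. In this paper we solve the problem by a different route.

Put $\Delta=\nu_+\nu_--1$. If $\Delta=0$, the map is uniform and the spins are independent, so~\cite{BL1} applies. We therefore assume $\Delta\ne0$ and, by symmetry, $\nu_+\ge\nu_-$. We write $\bs=-\sigma$.

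The limit depends on a parameter $t$, which will be a weight per face. Let $\rho_\sigma=\nu_\sigma^2-2\nu_\bs$, and let $(Q,R,\varphi)$ be the solution of
\begin{equation}\label{planar}
Q^2-2(1-\varphi)R=\rho_-,\quad R^2-2(1-\varphi)Q=\rho_+,\quad \varphi\Bigl(RQ-1+\frac\varphi2\Bigr)=4\Delta^3t
\end{equation}
that equals $(\nu_-,\nu_+,0)$ at $t=0$. Let $\mu$ be the largest real root of $\mu^6-R\mu^4+Q\mu^2-1=0$, and put $\kappa=\mu(R-\mu^2)$ and $m=\mu^3+\mu^{-3}$. Thus
\begin{equation}\label{RQ}
R=\mu^2+\kappa/\mu,\qquad Q=\mu^{-2}+\kappa\mu,\qquad RQ-1=\kappa(m+\kappa).
\end{equation}
Let $t_c$ be the first positive value of $t$ at which $\kappa^2=\varphi$; see Lemma~\ref{branch}. For $0<t<t_c$ define $\xi>0$ by $\varphi\cosh^2\xi=\kappa^2$, and set
\begin{equation}\label{NA}
N=\frac{\kappa\tanh\xi}{12\Delta^3}\bigl((2\kappa^2+4\varphi)m+9\kappa\varphi\bigr),\qquad
A=N-2t\xi,\qquad p_\pm=\frac{\kappa\tanh\xi}{6\Delta N}\,\mu^{\pm1}.
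\end{equation}

A \emph{disk} $\dd$ is a finite planar Ising map in which some half-edges, at least one, are left unpaired. These \emph{free} half-edges must all lie in the same face, and the other faces are called inner. The spins at the free half-edges form a cyclic word $\p\dd$. Let $\wt(\dd)$ be the product of the edge weights, times $t$ for each inner face. We write $\dd\subset\m$ if $\dd$ embeds in $\m$, injectively on vertices, preserving the root, the cyclic orders and the spins.

For a word $w$ in the letters $\pm$, let $W(w)$ be the total weight, with $t$ per face, of the planar maps having one special rooted vertex whose half-edges carry the letters of $w$. All other vertices are cubic and carry spins, and $W(\emptyset)=t$. We consider functions $p$ of cyclic words with $p(\emptyset)=0$ that satisfy the \emph{linearized loop equation}
\begin{equation}\label{loop}
p(\sigma w)=\sum_{\tau=\pm}\nu_{\sigma\tau}\Bigl(p(\tau\tau w)+\sum_{w=w_1\tau w_2}\bigl(W(w_1)p(w_2)+p(w_1)W(w_2)\bigr)\Bigr).
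\end{equation}
Such a solution is \emph{normalized} if $p({+}{+}{+})+p({-}{-}{-})=1$.

For a finite map $\m$, let $E_\m$ be the law of $\m$ rerooted at a uniformly chosen half-edge. Finally, define
\begin{equation}\label{nuc}
\nu_c(\theta)=1+2\sqrt{1+\frac6{\cosh^2\xi_c}},\quad\text{where}\quad
1-2\theta=\frac{3\xi_c\,(4\cosh^2\xi_c+1)}{\sinh\xi_c\cosh\xi_c\,(2\cosh^2\xi_c+13)} .
\end{equation}

\begin{thm}\label{main}
Let $0<\theta<\frac12$. There is a unique $t\in(0,t_c)$ with $A/N=2\theta$. For this $t$, equation~\eqref{loop} has a unique normalized solution with $p(\pm)=p_\pm$, and there is a unique probability measure $\PP_\theta$ on infinite Ising maps such that
\begin{equation}\label{markov}
\PP_\theta(\dd\subset\m)=\wt(\dd)\,p(\p\dd)\qquad\text{for every disk }\dd .
\end{equation}
Under $\PP_\theta$, almost surely all faces are finite and the underlying surface is the plane. Let $n\to\infty$ with $g/n\to\theta$.
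\begin{enumerate}
\item[{\rm(i)}] If $\nu_+>\nu_-$, or if $\nu_+=\nu_-\le\nu_c(\theta)$, then $E_{\m_{g,n}}\to\PP_\theta$ in probability. In particular, the law of $\m_{g,n}$ converges to $\PP_\theta$.
\item[{\rm(ii)}] If $\nu_+=\nu_->\nu_c(\theta)$, then $\PP_\theta$ differs from its image $\overline\PP_\theta$ under the spin flip. The random measure $E_{\m_{g,n}}$ converges in distribution to a uniform choice between $\PP_\theta$ and $\overline\PP_\theta$. In particular, the law of $\m_{g,n}$ converges to $\frac12(\PP_\theta+\overline\PP_\theta)$.
\end{enumerate}
In both cases, the probability that $E_{\m_{g,n}}$ lies outside a given neighbourhood of the set of limits is exponentially small in $n$.
\end{thm}

Since the faces of the limit are finite, the dual triangulations, with spins on their triangles, also converge in the usual local topology. Part~(ii) says that the two phases do not share a large map. It is an analogue of the theorem of Montanari, Mossel and Sly~\cite{MMS} for locally tree-like graphs.

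\begin{rmk}
As $\theta$ increases from $0$ to $\frac12$, the threshold $\nu_c(\theta)$ decreases from the planar critical value $1+2\sqrt7$ of~\cite{BK} to the critical value $3$ of the cubic tree. As $\nu_\pm\to1$, the relation $A/N=2\theta$ becomes $1-2\theta=3\xi\coth\xi/(\cosh^2\xi+2)$, which is the relation of~\cite{BL1}. We do not treat the endpoints $\theta=0$ and $\theta=\frac12$.
\end{rmk}

\paragraph{Organization of the paper}
Section~\ref{s2} derives the string equations and studies the function $A$. Section~\ref{s3} uses them to obtain the enumerative estimates that we need. Section~\ref{s4} shows that every local law of maximal exponential weight solves the loop equation. Section~\ref{s5} identifies these laws and proves Theorem~\ref{main}. Throughout, $c$ and $C$ are positive constants that may change from line to line.

\section{String equations}\label{s2}

Define
\[
Z_g(t)=\sum_nZ_{g,n}t^{n+2-2g},\qquad F_g(t)=\sum_n\frac{Z_{g,n}}{6n}t^{n+2-2g},\qquad F=\sum_{g\ge0}\e^{2g}F_g .
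\]
A \emph{leg} is a vertex of degree one with a prescribed spin. Let $f,r_+,r_-$ be the generating series of unrooted maps with two labelled legs, of spins $(+,-)$, $(+,+)$, $(-,-)$ respectively. Let $G_\sigma$ be the series of maps with one leg, of spin $\sigma$. In each series a map of genus $g$ with $k$ faces has the additional weight $\e^{2g}t^k$. Put
\[
\alpha_\sigma=\frac{G_\sigma(t+\e/2)-G_\sigma(t-\e/2)}{\e},\quad
\bQ=\nu_--2\Delta\alpha_+,\quad \bR=\nu_+-2\Delta\alpha_-,\quad \Phi=4\Delta^2f,
\]
and $S=\cosh(\frac\e2\p_t)$. For any series $X$ we write $X_g$ for the coefficient of $\e^{2g}$. The series $f,r_\pm,\alpha_\pm$ have non-negative coefficients.

To attach a leg to a map, one subdivides an edge and joins the new vertex to the leg, on one of the two sides. Apart from finitely many planar maps, each two-leg map arises in one way by attaching its legs in turn to a map without legs. So, up to bounded factors and with finitely many exceptions,
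\begin{equation}\label{fZ}
[t^k]f_g\asymp(k+2g)\,[t^k]Z_g .
\end{equation}

The next lemma is the classical solution of the two-matrix model~\cite{IZ,Me,BK}, in our variables.

\begin{lem}\label{string}
We have $r_+=f\,S\bR$, $r_-=f\,S\bQ$,
\begin{equation}\label{toda}
f=t\exp\bigl(\e^{-2}(F(t+\e)-2F(t)+F(t-\e))\bigr),
\end{equation}
and
\begin{equation}\label{str}
\begin{gathered}
\bQ^2-2\bR+2S(\Phi\,S\bR)=\rho_-,\qquad \bR^2-2\bQ+2S(\Phi\,S\bQ)=\rho_+,\\
\Phi\,\bigl((S\bR)(S\bQ)-1+(S^2-\tfrac12)\Phi\bigr)=4\Delta^3t .
\end{gathered}
\end{equation}
\end{lem}

\begin{prf}
The identities are polynomial in $\nu_\pm$ coefficientwise, so we may assume $\Delta>0$. Let
\[
V=\frac{\nu_-x_+^2+\nu_+x_-^2-2x_+x_-}{2\Delta}-\frac{x_+^3+x_-^3}3 ,
\]
and expand all integrals formally in the cubic terms. By Wick's formula, the integral of $e^{-\mathrm{tr}V/\e}$ over pairs of Hermitian matrices of size $j$, divided by its Gaussian value, is $\exp(\e^{-2}F(j\e))$. By~\cite{IZ,Me} the integral is proportional to $h_0\cdots h_{j-1}$. Here $\langle P_i^+P_j^-\rangle=h_j\delta_{ij}$, the $P_j^\sigma(x_\sigma)$ are monic of degree $j$, and $\langle\cdot\rangle$ denotes integration against $e^{-V/\e}dx_+dx_-$. Write
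\[
x_\sigma P_j^\sigma=P^\sigma_{j+1}+a^\sigma_jP^\sigma_j+b^\sigma_jP^\sigma_{j-1}+s^\sigma_jP^\sigma_{j-2}+\cdots .
\]
Adding linear terms to $V$ and differentiating shows that $a_0^\sigma+\dots+a^\sigma_{j-1}$ is the mean of $\mathrm{tr}\,x_\sigma$, that $b_j^\sigma$ is its variance, and that $h_j/h_{j-1}$ is the covariance of the two traces. Hence
\[
a_j^\sigma=\alpha_\sigma\bigl((j+\tfrac12)\e\bigr),\qquad b_j^\sigma=r_\sigma(j\e),\qquad h_j/h_{j-1}=f(j\e).
\]
The Gaussian value of $h_j/h_{j-1}$ is $j\e$, which gives~\eqref{toda}. Next, integration by parts gives
\[
\langle(\nu_\bs x_\sigma-\Delta x_\sigma^2-x_\bs)P_j^\sigma P_i^\bs\rangle=\Delta\e\langle(P_j^\sigma)'P_i^\bs\rangle .
\]
For $i=j+2$ this yields $s_j^\bs=-\Delta f(j\e)f(j\e-\e)$. For $i=j+1,j,j-1$ it yields
\begin{gather*}
r_\bs=f(\nu_\bs-2\Delta S\alpha_\sigma),\qquad \alpha_\bs=\nu_\bs\alpha_\sigma-\Delta(\alpha_\sigma^2+2Sr_\sigma),\\
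\Delta t=r_\sigma(\nu_\bs-2\Delta S\alpha_\sigma)-f+\Delta^2f\,(4S^2-2)f .
\end{gather*}
These hold for all large $j$, hence as series in $t$ and $\e$. They are equivalent to the remaining assertions.
\end{prf}

Changing the spin of a leg changes a weight by a bounded factor, so $r_{\pm,g}\asymp f_g$ coefficientwise. Since $2\Delta fS\alpha_\sigma=\nu_\bs f-r_\bs$ and $f_0\ge t$, we obtain
\begin{equation}\label{dom}
t\,\alpha_{\pm,g}(t)\le Cf_g(t).
\end{equation}

At $\e=0$ the system~\eqref{str} becomes~\eqref{planar}. If we linearize~\eqref{str} at $(Q,R,\varphi)$ and treat $S$ as a number, we obtain the matrix
\[
\mathcal L(S)=\begin{pmatrix}2Q&2(\varphi S^2-1)&2RS\\ 2(\varphi S^2-1)&2R&2QS\\ \varphi RS&\varphi QS&RQ-1+\varphi S^2\end{pmatrix}.
\]
Its determinant is $4D(\varphi S^2)$, where
\[
D(s)=(RQ-1)^2-(R^3+Q^3-RQ+3)s+(RQ+3)s^2-s^3 .
\]
Let $M_1,M_2,M_3$ be the roots of $M^3-RM^2+QM-1$. Comparing elementary symmetric functions gives
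\begin{equation}\label{Dfact}
D(s)=\prod_{i=1}^3(s_i-s),\qquad s_i=M_i(R-M_i)^2=2+\frac{M_j}{M_k}+\frac{M_k}{M_j},
\end{equation}
where $\{i,j,k\}=\{1,2,3\}$. We take $M_1=\mu^2$, so that $s_1=\kappa^2$.

\begin{lem}\label{branch}
The number $t_c$ exists, and $Q,R,\varphi$ are analytic on $[0,t_c)$ and continuous on $[0,t_c]$. On $[0,t_c]$ we have $\kappa/\Delta>0$ and $R\ge Q>0$, with $R=Q$ if and only if $\nu_+=\nu_-$. Moreover,
\begin{equation}\label{noroot}
D(s)\neq0\qquad\text{for real }s<\kappa^2 .
\end{equation}
The series $f_g,\alpha_{\pm,g},Z_g$ converge for $|t|<t_c$.
\end{lem}

\begin{prf}
The Jacobian of~\eqref{planar} is $4D(\varphi)$, and it equals $4\Delta^2$ at $t=0$. Let $[0,T)$ be the largest interval on which the solution continues analytically with $D(\varphi)\ne0$. Solving~\eqref{str} order by order in $\e$ shows that all $f_g$ and $\alpha_{\pm,g}$ are analytic along $[0,T)$. By Pringsheim's theorem they converge for $|t|<T$, and by~\eqref{fZ} so does $Z_g$.

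At $\e=0$ the equations for $\alpha_\pm$ give $\alpha_\sigma=\sum_\tau\nu_{\sigma\tau}(\alpha_\tau^2+2r_\tau)$. Therefore $\alpha_{\sigma,0}\le1/\nu_\sigma$, and $r_{\pm,0}$ and $f_0$ are bounded. By~\eqref{planar}, $T$ is finite. These increasing functions have limits at $T$, and $D(\varphi)=0$ there by the implicit function theorem. Also $R=r_{+,0}/f_0$ and $Q=r_{-,0}/f_0$ are positive. If $R=Q$ at some point, then $\rho_+=\rho_-$ and so $\nu_+=\nu_-$. The converse holds by symmetry. Hence $R\ge Q$.

The cubic has no negative root, its value at $1$ is $Q-R$, and the product of its roots is $1$. If $R>Q$, it therefore has exactly one root in $(1,\infty)$, and this root is simple. If $R=Q$, its roots are $1$ and the solutions of $M+M^{-1}=R-1$. It follows that $\mu$ is continuous on $\{R\ge Q>0\}$ and analytic for $R>Q$.

If the three roots are real, order them as $M_1\ge1\ge M_2\ge M_3$. Then $M_2/M_3\le M_1/M_2\le M_1/M_3$, so $s_1$ is the least root of $D$. Otherwise $s_2,s_3$ are real only if $M_1=1$. In that case $R=Q<3$ and $s_2=s_3=R+1>(R-1)^2=s_1$. This proves~\eqref{noroot}.

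At $t=0$ we have $\kappa^2>0=\varphi$ by~\eqref{RQ}. Since $D(\kappa^2)=0$, the inequality $\kappa^2>\varphi$ persists on $[0,T)$, and~\eqref{noroot} forces equality at $T$. Thus $T=t_c$. Finally, $\kappa$ does not vanish, and at $t=0$ it has the sign of $\Delta$, because $m+\kappa=\mu R+\mu^{-3}>0$.
\end{prf}

The proof of the next lemma shows that $A$ is a period of the spectral curve around a loop through a double point. Such periods are known in physics as instanton actions~\cite{KK}.

\begin{lem}\label{action}
The function $A$ is $C^1$ in $(t,\nu_+,\nu_-)$ for $0<t<t_c$ and $\nu_+\ge\nu_-$, up to the diagonal $\nu_+=\nu_-$, and
\begin{equation}\label{dA}
\frac{\p A}{\p t}=-2\xi,\qquad -\frac1{3N}\frac{\p A}{\p\nu_\sigma}=\frac{\nu_\bs}{\Delta}-\frac{\nu_\sigma p_\bs-p_\sigma}{\Delta^2}.
\end{equation}
As $t$ goes from $0$ to $t_c$, it decreases from $A(0)=\kappa^3m/(6\Delta^3)|_{t=0}$ to $0$.
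\end{lem}

\begin{prf}
Let $\gamma=\kappa/\cosh\xi$, so that $\gamma^2=\varphi$, and put $T=4\Delta^3t$. Consider the curve
\[
x=\gamma z-Q+\frac{\gamma R}z-\frac{\gamma^2}{2z^2},\qquad y=\frac\gamma z-R+\gamma Qz-\frac{\gamma^2z^2}2 .
\]
By~\eqref{RQ}, the points $z=\mu e^{\pm\xi}$ have the same image $(x,y)$. Integration between them gives
\begin{align*}
\int y\,dx=-2\xi T&+\frac{\gamma^3}3(2\mu^{-3}-\mu^3)\sinh3\xi\\
&+\gamma^2(Q\mu^2-R\mu^{-2})\sinh2\xi+\gamma^3(R\mu+2Q\mu^{-1})\sinh\xi ,
\end{align*}
which equals $4\Delta^3A$ by~\eqref{RQ}.

Let $\nu_+>\nu_-$, and let a dot denote a derivative in the parameters. The path is closed in the $(x,y)$-plane, so the derivative of the integral is $\int(\dot y\,dx-\dot x\,dy)$. By~\eqref{planar},
\[
x^2+2y=\rho_--\frac{2T}x+O(x^{-2})\ \ (z\to\infty),\qquad y^2+2x=\rho_+-\frac{2T}y+O(y^{-2})\ \ (z\to0).
\]
These expansions give the polar parts of $\dot y\,dx-\dot x\,dy$ at its only two poles, so this form equals $\bigl(\frac\gamma2(\dot\rho_-z+\dot\rho_+/z)-\dot T\bigr)dz/z$. Therefore
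\[
d(4\Delta^3A)=\kappa\tanh\xi\,(\mu\,d\rho_-+\mu^{-1}d\rho_+)-2\xi\,dT .
\]
The right-hand side is continuous up to the diagonal, and it gives~\eqref{dA}. The limits of $A$ follow from~\eqref{NA}, since $\xi\to0$ at $t_c$ and $\xi=O(|\log t|)$ at $0$. In particular $A$, $N$ and $p_\pm$ are positive.
\end{prf}

\section{Large genus estimates}\label{s3}

We begin with a rough upper bound, obtained with formal norms in the manner of Boutet de Monvel and Kr\'ee~\cite{BMK}.

\begin{lem}\label{gevrey}
For each $t_0\in(0,t_c)$ we have $f_g(t_0)\le C^{g+1}(2g)!$. In particular $Z_{g,n}\le C^n(2g)!$.
\end{lem}

\begin{prf}
For $X=\sum x_{kj}\e^k(t-t_0)^j$ put $\|X\|=\sum|x_{kj}|\,\delta^{2k+j}j!/(k+j)!$. This norm is submultiplicative, because $\binom{j_1+j_2}{j_1}\le\binom{k_1+j_1+k_2+j_2}{k_1+j_1}$. We have $\|t-t_0\|=\delta$, and the operator $\e\p_t$ has norm at most $\delta$. So for small $\delta$ the system~\eqref{str} is a small perturbation of the polynomial system~\eqref{planar} at $t_0$, whose Jacobian is invertible. The contraction principle gives a solution of finite norm with constant term $(Q,R,\varphi)(t_0)$. The formal solution with this constant term is unique, so $\|f\|<\infty$. The second bound follows from~\eqref{fZ}.
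\end{prf}

Maps with few faces are counted by the usual first moment computation for random cubic graphs; see for instance~\cite{BRW}.

\begin{lem}\label{few}
There are integers $g=g(n)$ with $2g=n+o(n)$ and $Z_{g,n}\ge n!\,A(0)^{-n}e^{o(n)}$.
\end{lem}

\begin{prf}
Let $I_n$ be the mean Ising partition function of a uniform pairing of the $6n$ half-edges of $2n$ vertices. The total weight of all cubic ribbon graphs of this size, connected or not, each divided by its number of automorphisms, is
\[
T_n=\frac{(6n-1)!!}{(2n)!\,9^n}\,I_n=n!\,6^nI_n\,e^{o(n)} .
\]
By Stirling's formula, $n^{-1}\log I_n$ converges to the maximum of
\[
3\sum_{\sigma,\tau}\pi_{\sigma\tau}\log\frac{\nu_{\sigma\tau}}{\pi_{\sigma\tau}}+4\sum_\sigma\pi'_\sigma\log\pi'_\sigma
\]
over symmetric probability vectors $(\pi_{\sigma\tau})$, where $\pi'$ is the marginal. Put $a_\pm=\kappa\mu^{\pm1}/\Delta$ at $t=0$. By~\eqref{RQ}, $\sum_\tau\nu_{\sigma\tau}a_\tau^2=a_\sigma$, and $a_+^3+a_-^3=6A(0)$. The choice $\pi_{\sigma\tau}=\nu_{\sigma\tau}a_\sigma^2a_\tau^2/(6A(0))$ gives the value $-\log(6A(0))$. Hence $T_n\ge n!A(0)^{-n}e^{o(n)}$.

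Deleting two vertices and pairing the loose ends at random shows that $I_n\asymp I_{n-1}$. So $\binom nkT_kT_{n-k}/T_n$ is at most $C^k$, and it is also at most $e^{o(n)}$. Using the first bound for small $k/n$ and the second otherwise, we get $\sum_{1\le k\le n/2}T_kT_{n-k}=o(T_n)$. Thus the connected graphs dominate, and some $g$ satisfies the required inequality. Lemma~\ref{gevrey} and $2g\le n+1$ then force $2g=n+o(n)$.
\end{prf}

Define $\A(t)$ by $1/\A(t)=\limsup_g(f_g(t)/(2g)!)^{1/2g}$. By the two lemmas, $0<\A\le A(0)$ on $(0,t_c)$. The function $-\log\A$ is convex in $\log t$, so $\A$ is continuous. The next proposition transports a lower bound from one value of $t$ to another. Its proof uses a penalized maximum, as in the theory of viscosity solutions~\cite{CL}.

\begin{prp}\label{transport}
Let $0\le t_0<t_1<t_c$. Let $B=A+\mathrm{const}$ be positive on $[t_0,t_1]$, with $\A\ge B$ on $(t_0,t_1]$. Let $\hbar\to0$ along a sequence. Suppose that there are integers $g$ with $2g\hbar\to B(t_0)$ and
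\[
f_g(t)\ge(2g)!\,B(t_0)^{-2g}e^{o(g)}\qquad\text{for each }t\in(t_0,t_1].
\]
Then there are integers $g$ with $2g\hbar\to B(t_1)$ and $f_g(t_1)\ge(2g)!\,B(t_1)^{-2g}e^{o(g)}$.
\end{prp}

\begin{prf}
\emph{Step 1: a maximum.} Since $f_h$ increases in $t$ and $B$ is continuous,
\begin{equation}\label{unif}
f_h(t)\le(2h)!\,B(t)^{-2h}e^{o(h)}\qquad\text{uniformly on }(t_0,t_1].
\end{equation}
Put $x=2g\hbar$, $K=2/B(t_1)$ and
\[
H(g,t)=\hbar\log\bigl(\hbar^{2g}f_g(t)\bigr)+B(t)-K(x-B(t))^2 .
\]
From~\eqref{unif} and $x\log(x/eB)+B\le(x-B)^2/B$ we get
\[
H\le-\tfrac K2(x-B)^2+o(1)(1+x).
\]
Suppose that the conclusion fails. Then $\max_gH(g,t_1)\le-\omega<0$ along a subsequence.

Let $(g,t)$ maximize $H(g,t)-\delta^2/(t-t_0)$ over $g\ge0$ and $t\in(t_0,t_1]$. By the hypothesis at $t_0+\delta$, the maximum is at least $-\eta$ for small $\hbar$, where $\eta\to0$ as $\delta\to0$. Fix a small $\delta$. Then $x-B(t)=O(\sqrt\eta)$ and
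\begin{equation}\label{low}
f_g(t)\ge(2g)!\,B(t)^{-2g}e^{-C\eta g},
\end{equation}
with $C$ independent of $\delta$. The penalty keeps $t$ away from $t_0$, and the monotonicity of $f_g$ keeps it away from $t_1$. Along a subsequence, $t\to t_*\in(t_0,t_1)$ and $2K(x-B(t))\to\beta$. Put
\[
u=\hbar e^{-\beta},\qquad \lambda=e^{-\beta}\Bigl(2\xi(t_*)(1+\beta)-\frac{\delta^2}{(t_*-t_0)^2}\Bigr)<2\xi(t_*).
\]
Since $B'=-2\xi$, maximality gives
\begin{align}
\limsup\,u^{2j}f_{g+j}(t+us)/f_g(t)&\le e^{\lambda s}&&(j\in\mathbb Z,\ s\in\mathbb R),\label{loc}\\
f_{g-h}(t+Lu)&\le C(C_0u)^{2h}f_g(t)&&(0\le h\le g).\label{glob}
\end{align}
Here $L$ is any fixed number, and $C_0$ depends on neither $L$ nor $\delta$. We take $L=2C_0$.

\emph{Step 2: the rescaled limit.} Let $X$ be one of $\bQ,\bR,\Phi$. By~\eqref{dom}, $|X_h(z)|\le Cf_h(|z|)$ for complex $z$ near $t_*$. By~\eqref{loc} and Montel's theorem, along a subsequence the functions
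\[
\zeta\mapsto u^{2j}X_{g+j}(t+u\zeta)/f_g(t)
\]
converge to entire functions bounded by $Ce^{\lambda\,\mathrm{Re}\,\zeta}$. By Liouville's theorem the limits are $v^X_je^{\lambda\zeta}$, where $(v_j^X)_{j\in\mathbb Z}$ is bounded. We have $v^\Phi_j\ge0$ and $v_0^\Phi=4\Delta^2$. Since $f_g$ is increasing, $\lambda\ge0$.

\emph{Step 3: the nonlinear terms.} The equations~\eqref{str} are polynomials of degree at most three in the shifted series $X(t+a\e)$, $|a|\le1$. Let $X^{[\ell]}$ be the coefficient of $\e^\ell$ in such a series, and fix $j$. We use Cauchy's estimate in two ways: on small fixed circles with~\eqref{unif}, and on the circle of radius $Lu$ with~\eqref{loc} and~\eqref{glob}. This gives
\begin{equation}\label{cauchy}
|X^{[\ell]}|\le\ell!\,B(t)^{-\ell}e^{o(\ell)},\qquad |X^{[2g+2j-i]}|\le C(Lu)^iu^{-2j}f_g(t)\quad(i\ge0).
\end{equation}
In the second bound, the term coming from $X_{g-h}$ carries a factor $4^{-h}$, so the sum over $h$ is dominated.

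Take the coefficient of $\e^{2g+2j}$ in~\eqref{str} and divide it by $u^{-2j}f_g(t)$. Consider the products whose factor of highest order has order $2g+2j-i$, with $i\ge1$. Those with $i\le\vartheta g$ contribute at most
\[
C\sum_{1\le i\le\vartheta g}(i+1)!\,\bigl(2Lu/B(t_1)\bigr)^i=O(\hbar),
\]
if $\vartheta>0$ is small enough. This $\vartheta$ does not depend on $\delta$. For $i>\vartheta g$, the product of the factorials of the orders is at most $(2g)!\,e^{-cg}$, where $c$ depends only on $\vartheta$. By~\eqref{cauchy} and~\eqref{low}, these terms are exponentially small, provided $\delta$ was chosen small enough.

\emph{Step 4: the linear terms.} Let $(\mathsf Tv)_j=v_{j-1}$. By dominated convergence, the remaining terms give
\[
\mathcal L\bigl(\cosh(\lambda\sqrt{\mathsf T}/2)\bigr)\,(v^\bQ,v^\bR,v^\Phi)^{\top}=0,
\]
with $\mathcal L$ evaluated at $t_*$. Hence $d(\mathsf T)v^\Phi=0$, where $d(z)=D(\varphi\cosh^2(\lambda\sqrt z/2))$ is entire. Since $0\le\lambda<2\xi(t_*)$, we have $d(1)\ne0$ by~\eqref{noroot}.

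Write $d=d_1d_2$, where $d_1$ is a polynomial whose roots are the zeros of $d$ on the unit circle. The operator $d_2(\mathsf T)$ is invertible on bounded sequences, so $d_1(\mathsf T)v^\Phi=0$. Being bounded, $v^\Phi$ is a finite linear combination of sequences $z^j$ with $|z|=1$ and $z\ne1$. It is thus almost periodic with mean zero. As it is non-negative, it vanishes, which contradicts $v_0^\Phi>0$.
\end{prf}

\begin{prp}\label{growth}
Let $0<t<t_c$.
\begin{enumerate}
\item[{\rm(a)}] We have $\limsup_g(Z_g(t)/(2g)!)^{1/2g}=1/A$, and the same holds for $f_g$.
\item[{\rm(b)}] For each $\eta>0$, the terms with $|n/2g-N/A|>\eta$ contribute $O((2g)!A^{-2g}e^{-cg})$ to $\sum_nnZ_{g,n}t^{n+2-2g}$.
\item[{\rm(c)}] If $n/2g\to N/A$, then $Z_{g,n}t^{n+2-2g}=(2g)!\,A^{-2g}e^{o(g)}$.
\end{enumerate}
\end{prp}

\begin{prf}
We claim that $\A-A$ is non-increasing. Otherwise, by continuity, there are $0<t_0<t_1$ and a constant $b>-A(t_1)$ such that $\A-A$ equals $b$ at $t_0$ and exceeds $b$ on $(t_0,t_1]$. Apply Proposition~\ref{transport} with $B=A+b$, along genera that realize the upper limit at $t_0$. It gives $\A(t_1)\le B(t_1)$, a contradiction.

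Since $A\to0$ at $t_c$, the claim implies $\A\ge A$. By Lemma~\ref{few}, Proposition~\ref{transport} now applies with $t_0=0$ and $B=A$, for \emph{every} sequence $\hbar\to0$. In particular $\A=A$, and~(a) follows from~\eqref{fZ} and the continuity of $A$. Part~(b) is the Chernoff bound obtained from~(a) at nearby values of $t$, because $1-t\p_tA/A=N/A$.

It remains to prove the lower bound in~(c). Fix a small $\eta>0$ and take $\hbar=A/(2(1-\eta)g)$. Proposition~\ref{transport} and~(b) give a pair $(g_1,n_1)=(1-\eta)(g,n)+o(n)$ for which~(c) holds. Put $g_2=g-g_1$. Lemma~\ref{few} gives $g_3\le g_2$ with $g_2-g_3=o(n)$ and $Z_{g_3,2g_2-1}\ge(2g_2)!\,c^{g_2}$. Joining two root edges by a bridge, or inserting a double edge into the root edge, shows that
\[
Z_{h+h',l+l'+1}\ge cZ_{h,l}Z_{h',l'},\qquad Z_{h,l+1}\ge cZ_{h,l}.
\]
We join maps from the two families above and $g_2-g_3$ two-vertex maps of genus one. The result has genus $g$ and at most $2n$ vertices, since $N/A>1$. We then add double edges to reach the right size. This gives
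\[
Z_{g,n}t^{n+2-2g}\ge(2g_1)!\,(2g_2)!\,A^{-2g}c^{\eta n}e^{o(n)},
\]
and we let $\eta\to0$.
\end{prf}

\begin{lem}\label{theta}
The function $A/N$ is a decreasing bijection from $(0,t_c)$ to $(0,1)$. If $\nu_+=\nu_-=\nu$ and $A/N=2\theta$, then $\mu>1$ if and only if $\nu>\nu_c(\theta)$.
\end{lem}

\begin{prf}
By convexity of $-\log A$ in $\log t$, the ratio $2t\xi/A$ is non-decreasing. If it were constant on an interval, $\xi$ would be a multiple of a negative power of $t$ there. This is impossible because $\cosh\xi$ is algebraic in $t$. Moreover,
\begin{equation}\label{thetaeq}
1-\frac AN=\frac{2t\xi}N=\frac{\xi}{\tanh\xi}\cdot\frac{3\varphi\,(2\kappa(m+\kappa)+\varphi)}{\kappa\,((2\kappa^2+4\varphi)m+9\kappa\varphi)}
\end{equation}
tends to $0$ at $t=0$ and to $1$ at $t_c$. This proves the first assertion.

Now let $R=Q$. Then $\mu>1$ if and only if $R>3$, and $(\nu-1)^2=(R-1)^2+2\varphi R$. If $\nu<1$, then $R<1$ because $\kappa<0$. Let $\nu>1$. If $R=3$, then $m=\kappa=2$ and $\varphi=4/\cosh^2\xi$, and the last relation and~\eqref{thetaeq} become~\eqref{nuc}. The second equation of~\eqref{nuc} reads $b(\xi_c)/\xi_c=1/(1-2\theta)$, where
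\[
b(0)=0,\qquad b'(\xi)=1+\frac{16\sinh^6\xi}{3(4\cosh^2\xi+1)^2}.
\]
Since $b'$ increases from $1$ to $\infty$, this equation has exactly one positive solution. For fixed $\theta$, the continuous function $R$ of $\nu$ can therefore equal $3$ only at $\nu_c(\theta)$. We have $R<3$ for $\nu\le3$. On the other hand, $R\le3$ implies $\varphi<\kappa^2\le4$ and so $(\nu-1)^2<28$. The second assertion follows.
\end{prf}

\section{Loop equation}\label{s4}

Fix $t\in(0,t_c)$. From now on the weight of a finite map includes a factor $t$ per face. Call a probability measure $\PP$ on $\M$ \emph{dominant} if, for every weak neighbourhood $U$ of $\PP$, the total weight $Z_g(U)$ of the maps of genus $g$ with $E_\m\in U$ satisfies
\[
\limsup_g\bigl(Z_g(U)/(2g)!\bigr)^{1/2g}=1/A .
\]
A dominant measure is carried by infinite maps, since finite maps are isolated in $\M$.

We study a dominant $\PP$ by means of a soft conditioning. Let $\Lambda$ be a finite family of events, each depending on a bounded neighbourhood of the root, and let $\delta>0$ be small in terms of $\Lambda$. For a map with $2n$ vertices put
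\[
\chi(\m)=\exp\Bigl(-\delta n\sum_{Y\in\Lambda}|E_\m(Y)-\PP(Y)|\Bigr).
\]
This does not depend on the root. A modification of $\m$ involving $j$ vertices changes $\log\chi$ by at most $C_\Lambda\delta j$. Let $Z_g^\chi$ be the total weight in genus $g$ after multiplication by $\chi$.

By dominance and Proposition~\ref{growth}(b), $Z_G^\chi=(2G)!A^{-2G}e^{o(G)}$ along some sequence of genera $G$. Choose $g\le G$ to maximize $(A+\delta)^{2g}Z^\chi_g/(2g)!$. By Proposition~\ref{growth}(a) we have $g=G-o(G)$, and
\begin{equation}\label{record}
Z_g^\chi=(2g)!\,A^{-2g}e^{o(g)},\qquad \frac{Z^\chi_{g-h}}{(2g-2h)!}\le(A+\delta)^{2h}\frac{Z_g^\chi}{(2g)!}\quad(0\le h\le g).
\end{equation}
All limits in $g$ below are taken along this sequence. By Proposition~\ref{growth}(a,b), under the $\chi$-weighted probability measure in genus $g$,
\begin{equation}\label{conc}
n/2g\to N/A\quad\text{and}\quad E_\m(Y)\to\PP(Y)\ \ (Y\in\Lambda)\qquad\text{in probability}.
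\end{equation}
Also, for every constant $C$,
\begin{equation}\label{conv}
\sum_{1\le h\le g/2}\min\Bigl\{C^h(2h)!\,Z^\chi_{g-h},\ (2h)!\,(2g-2h)!\,A^{-2g}e^{o(g)}\Bigr\}=o(Z_g^\chi).
\end{equation}
Indeed, after division by $Z_g^\chi$ the first entry is at most $(C'h^2/g^2)^h$, which suffices for small $h/g$. The second is $e^{o(g)}/\binom{2g}{2h}$, which suffices for the other $h$.

The next lemma combines Tutte's decomposition for arbitrary boundary words, as in~\cite{St}, with the peeling exploration, as in~\cite{Cu,BL1}.

\begin{lem}\label{peel}
If $\PP$ is dominant, then $\PP(\dd\subset\m)=\wt(\dd)p(\p\dd)$ for a normalized solution $p\ge0$ of~\eqref{loop}. No other probability measure on infinite maps satisfies this formula with the same $p$.
\end{lem}

\begin{prf}
Let $\dd,\dd'$ be disks with the same boundary word. Replacing $\dd$ by $\dd'$ is a bijection between the maps of genus $g$ that contain them. It multiplies the weight by $\wt(\dd')/\wt(\dd)$, and $\chi$ by $e^{O(\delta)}$. Include the events $\dd\subset\m$ and $\dd'\subset\m$ in $\Lambda$, use~\eqref{conc}, and let $\delta\to0$. We find that $\PP(\dd\subset\m)/\wt(\dd)$ depends only on $\p\dd$. Every non-empty word is the boundary of a cycle with outgoing half-edges, so $p$ is well defined. The one-vertex disks give the normalization.

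Let $\p\dd=\sigma w$, and let $e$ be the free half-edge carrying the first letter. In a map $\m\supset\dd$ of genus $g$ there are two possibilities. The half-edge $e$ may lead to a new vertex of spin $\tau$, which gives a disk with boundary $\tau\tau w$. Or it may be paired with another free half-edge, so that $w=w_1\tau w_2$.

In the second case, contract $\dd$ to a vertex and cut along the resulting loop. This gives two special vertices with words $w_1$ and $w_2$. They lie either in one map of genus $g-1$, or in two maps of genera $h\le g/2$ and $g-h$. Replace each special vertex of positive degree by a cycle of cubic vertices, and mark a half-edge on it. This operation is injective and changes the weight by a bounded factor. In particular $W(w)\le C_wZ_0(t)<\infty$.

The connected case has $\chi$-weight at most $CgZ^\chi_{g-1}+o(Z_g^\chi)$ by Proposition~\ref{growth}(b), and this is $o(Z_g^\chi)$ by~\eqref{record}. For the disconnected case fix $t'\in(t,t_c)$. If $\delta$ is small, the effect on $\chi$ of the component of genus $h$ is absorbed by replacing $Z_h(t)$ with $C^{h+1}Z_h(t')$. Using also $\chi\le1$, we see from~\eqref{conv} that the terms with $h\ge1$ contribute $o(Z_g^\chi)$. The terms with $h=0$ whose planar component has more than $2L$ vertices contribute at most
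\[
CZ_g^\chi\sum_{n>L}Z_{0,n}t'^{\,n+2},
\]
with $C$ independent of $L$ and $\Lambda$.

In all remaining cases, $\m$ contains one of finitely many disks $\dd'\supset\dd$. Each is obtained either by adding a vertex, or by pairing $e$ and filling one side with a planar map. Include these events in $\Lambda$, let $g\to\infty$, and then let $L\to\infty$. We obtain
\[
\PP(\dd\subset\m)\le\sum_{\dd'}\PP(\dd'\subset\m).
\]
For infinite maps the events on the right are disjoint, so equality holds. Division by $\wt(\dd)$ gives~\eqref{loop}.

Finally, start from the root vertex and repeat this step, always at the oldest free half-edge. Under any measure on infinite maps that satisfies the formula, \eqref{loop} shows that this produces almost surely a sequence of disks $\dd_0\subset\dd_1\subset\cdots$ with union $\m$. Its law is determined by $p$.
\end{prf}

\begin{lem}\label{unique}
A normalized solution of~\eqref{loop} is determined by $p(+)$ and $p(-)$. If it comes from a dominant measure, the probability $\pi_\sigma$ that both ends of the root edge have spin $\sigma$ satisfies
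\begin{equation}\label{pi}
\frac{\pi_\sigma}{\nu_\sigma}=\frac{\nu_\bs-p(\bs\bs)}\Delta,\qquad p(\bs\bs)=\frac{\nu_\sigma p(\bs)-p(\sigma)}{\Delta}.
\end{equation}
\end{lem}

\begin{prf}
Let $L_\tau(w)$ be the expression in the large parentheses in~\eqref{loop}. Inverting the matrix $(\nu_{\sigma\tau})$ gives
\begin{equation}\label{inv}
\Delta L_\sigma(w)=\nu_\bs\,p(\sigma w)-p(\bs w).
\end{equation}
This expresses $p(\sigma\sigma w)$ through shorter words. Now take $\sigma=+$, apply~\eqref{inv} to the words ${+}w$ and $w{+}$, and subtract. By cyclic invariance the longest terms cancel, so $p({-}{+}w)-p({+}{-}w)$ is expressed through shorter words. This exchange turns an alternating word of length at least four into one with two equal adjacent letters. By induction, $p$ is determined by $p(+)$, $p(-)$ and $p({+}{-})$.

For $|w|\le1$ we have $L_\sigma(w)=p(\sigma\sigma w)$. So~\eqref{inv} gives the second formula in~\eqref{pi}, and also
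\[
\Delta p(\sigma\sigma\sigma)=\nu_\bs p(\sigma\sigma)-p({+}{-}),\qquad \Delta p(\sigma\sigma\bs)=\nu_\bs p({+}{-})-p(\bs\bs).
\]
The normalization now determines $p({+}{-})$. It also yields $\nu_\bs p(\sigma\sigma\sigma)-p(\bs\sigma\sigma)=\nu_\bs-p(\bs\bs)$. The first step of the exploration gives $\pi_\sigma=\nu_\sigma L_\sigma(\sigma\sigma)$, and the first formula follows from~\eqref{inv}.
\end{prf}

The last lemma of this section adapts the argument for finite degrees in~\cite{BL1}.

\begin{lem}\label{plane}
Under a dominant measure, almost surely all faces are finite and the underlying surface is the plane.
\end{lem}

\begin{prf}
All terms of~\eqref{loop} are non-negative. So changing one letter changes $p$ by a bounded factor, and $p(\sigma w)\ge\nu_\sigma p(\sigma\sigma w)$. Hence $p({+}w)\ge c\,p(\sigma\tau w)$ for all $\sigma,\tau,w$.

A corner of the outer face of $\dd_j$ lies between two consecutive free half-edges. Joining both to one new vertex puts the corner in an inner face, and this extension has conditional probability at least $c$ given $\dd_j$. If there is only one free half-edge, we attach to it instead a cycle of length two whose remaining half-edge points into the cycle. By L\'evy's zero--one law, the face at any given corner is almost surely finite. Each face is then an inner face of some $\dd_j$. The surface is therefore non-compact and exhausted by topological discs, so it is the plane.
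\end{prf}

\section{Identification of the limit}\label{s5}

\begin{lem}\label{segment}
Let $\PP$ be dominant. If $\nu_+>\nu_-$, then $p(\pm)=p_\pm$. If $\nu_+=\nu_-$, then $p(\pm)=ap_\pm+(1-a)p_\mp$ for some $a\in[0,1]$.
\end{lem}

\begin{prf}
Let $\nu'$ be close to $\nu=(\nu_+,\nu_-)$, and extend $A$ to $\nu'_+<\nu'_-$ by symmetry. We bound $Z_g(t)$ at $\nu'$ from below by the maps with $E_\m$ close to $\PP$ and $n/2g$ close to $N/A$. These have about $3n\pi_\sigma$ edges of type $\sigma\sigma$. By Proposition~\ref{growth}(a,b),
\[
\log A(t,\nu)-\log A(t,\nu')\ge\frac{3N}A\sum_\sigma\pi_\sigma\log\frac{\nu'_\sigma}{\nu_\sigma}.
\]
Off the diagonal, the vector $(3N\pi_\sigma/\nu_\sigma)_\sigma$ therefore equals $-\nabla_\nu A$. On the diagonal it lies on the segment between the two one-sided values of $-\nabla_\nu A$. It remains to compare~\eqref{dA} with~\eqref{pi}, where $(p(+),p(-))\mapsto(\pi_+,\pi_-)$ is an affine bijection.
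\end{prf}

The loop equation is linear, so it does not exclude $0<a<1$. For this we use the nonlinear relation~\eqref{toda}.

\begin{lem}\label{pure}
Every dominant measure satisfies $p(+)p(-)\le p_+p_-$.
\end{lem}

\begin{prf}
Write~\eqref{toda} as $f=te^U$, where
\[
U_g=\sum_{j=0}^g\frac2{(2j+2)!}\,\p_t^{2j+2}F_{g-j}.
\]
Then $gf_g=\sum_{h=1}^ghU_hf_{g-h}$ and $tU_h\le f_h$. So, coefficientwise in $t,\nu_+,\nu_-$,
\begin{equation}\label{ineq}
f_g\le f_0U_g+t^{-1}\sum_{0<h<g}f_hf_{g-h}.
\end{equation}
Let $\Lambda$ consist of the two events defining $\pi_+$ and $\pi_-$. Then $\chi(\m)$ depends only on the monomial $\e^{2g}t^k\nu_+^i\nu_-^l$ of $\m$. The same formula, with $n=k+2g-2$, defines $\chi$ on all monomials. Put $n_g=2gN/A$. We multiply each monomial in~\eqref{ineq} by $\chi$, sum over those with $n\le2n_g$, and let $g\to\infty$ as in~\eqref{record}.

Consider first the left-hand side. In a map with edge frequencies $\pi_\pm$, subdividing a uniform edge by a vertex of spin $\tau$ multiplies the weight on average by $\nu_\tau-\Delta\pi_{\bar\tau}/\nu_{\bar\tau}$. By~\eqref{pi} this equals $p(\tau\tau)$. So the $6n$ ways of attaching a leg of spin $\sigma$ give the total factor $6n\sum_\tau\nu_{\sigma\tau}p(\tau\tau)=6np(\sigma)$. By~\eqref{conc}, the left-hand side is at least
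\[
(e^{-C\delta}-o(1))\,6n_g\,p(+)p(-)\,Z_g^\chi .
\]

On the right-hand side, the products with $0<h<g$ contribute $o(gZ_g^\chi)$. This follows from~\eqref{conv} as in Lemma~\ref{peel}, because passing from $Z_{g-h}$ to $f_{g-h}$ costs a factor $O(g)$.

In $U_g$, each derivative contributes at most $k/t$, where $k$ is the number of faces. For fixed $j$ we may assume that $k/t\sim4g\xi/A$, by Proposition~\ref{growth}(b). By~\eqref{record}, the $j$-th term is at most $gZ_g^\chi C^{j+1}/(2j+2)!$ for all $j$, so we may pass to the limit term by term. The contribution of $f_0U_g$ is thus at most
\[
(e^{C\delta}+o(1))\,f_0(te^{C\delta})\,\frac{Z_g^\chi}{6n_g}\sum_{j\ge0}\frac2{(2j+2)!}\Bigl(\frac{4g\xi}A\Bigr)^{2j+2}\Bigl(\frac{A+\delta}{2g}\Bigr)^{2j}.
\]
Letting $\delta\to0$, we obtain $36N^2p(+)p(-)\le4f_0\sinh^2\xi$. Since $4\Delta^2f_0=\varphi=\kappa^2/\cosh^2\xi$, the right-hand side is $36N^2p_+p_-$.
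\end{prf}

\begin{prfn}{Theorem~\ref{main}}
Lemma~\ref{theta} gives $t$. The probability measures on $\M$ form a compact space. So the complement of any open set $U$ containing all dominant measures is covered by finitely many open sets of strictly smaller exponential weight. By Proposition~\ref{growth}(c), the probability that $E_{\m_{g,n}}\notin U$ is then $O(e^{-cn})$. In particular, a dominant measure exists.

In case~(i), either $\nu_+>\nu_-$ or $\mu=1$, and in the latter case $p_+=p_-$. Lemma~\ref{segment} therefore gives $p(\pm)=p_\pm$. By Lemmas~\ref{peel} and~\ref{unique} there is exactly one dominant measure, and it is characterized by~\eqref{markov}.

In case~(ii) we have $\mu>1$, so $p_+>p_-$. By Lemma~\ref{segment},
\[
p(+)p(-)=p_+p_-+a(1-a)(p_+-p_-)^2,
\]
and Lemma~\ref{pure} forces $a\in\{0,1\}$. The set of dominant measures is non-empty and invariant under the spin flip. Hence it consists of exactly two measures, $\PP_\theta$ and $\overline\PP_\theta$. By symmetry, each is approached with probability tending to $\frac12$.

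The law of $\m_{g,n}$ is the expectation of $E_{\m_{g,n}}$, which gives its convergence in both cases. The assertions on the faces and the surface follow from Lemma~\ref{plane}.
\end{prfn}

\begin{thebibliography}{99}

\bibitem{AMS} Albenque, M., M\'enard, L., Schaeffer, G., Local convergence of large random triangulations coupled with an Ising model. Trans. Amer. Math. Soc. {\bf 374} (2021), 175--217.

\bibitem{ACCR} Angel, O., Chapuy, G., Curien, N., Ray, G., The local limit of unicellular maps in high genus. Electron. Commun. Probab. {\bf 18} (2013), no.~86.

\bibitem{BRW} Borinsky, M., Ren, S., Wiesmann, M., An edge-bicolored graph approach to the Ising model on random regular graphs. arXiv:2607.07867.

\bibitem{BK} Boulatov, D.V., Kazakov, V.A., The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents. Phys. Lett. B {\bf 186} (1987), 379--384.

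\bibitem{BCL} Bousquet-M\'elou, M., Carrance, A., Louf, B., The Ising model on cubic maps: arbitrary genus. arXiv:2504.00768.

\bibitem{BMK} Boutet de Monvel, L., Kr\'ee, P., Pseudo-differential operators and Gevrey classes. Ann. Inst. Fourier {\bf 17} (1967), 295--323.

\bibitem{Bu} Budzinski, T., Local limits of random bipartite maps in high genus: the general case. arXiv:2403.04524.

\bibitem{BL1} Budzinski, T., Louf, B., Local limits of uniform triangulations in high genus. Invent. Math. {\bf 223} (2021), 1--47.

\bibitem{BL2} Budzinski, T., Louf, B., Local limits of bipartite maps with prescribed face degrees in high genus. Ann. Probab. {\bf 50} (2022), 1059--1126.

\bibitem{CT} Chen, L., Turunen, J., Critical Ising model on random triangulations of the disk: enumeration and local limits. Comm. Math. Phys. {\bf 374} (2020), 1577--1643.

\bibitem{CL} Crandall, M.G., Lions, P.-L., Viscosity solutions of Hamilton--Jacobi equations. Trans. Amer. Math. Soc. {\bf 277} (1983), 1--42.

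\bibitem{Cu} Curien, N., Planar stochastic hyperbolic triangulations. Probab. Theory Related Fields {\bf 165} (2016), 509--540.

\bibitem{IZ} Itzykson, C., Zuber, J.-B., The planar approximation. II. J. Math. Phys. {\bf 21} (1980), 411--421.

\bibitem{KK} Kazakov, V.A., Kostov, I.K., Instantons in non-critical strings from the two-matrix model. arXiv:hep-th/0403152.

\bibitem{Me} Mehta, M.L., A method of integration over matrix variables. Comm. Math. Phys. {\bf 79} (1981), 327--340.

\bibitem{MMS} Montanari, A., Mossel, E., Sly, A., The weak limit of Ising models on locally tree-like graphs. Probab. Theory Related Fields {\bf 152} (2012), 31--51.

\bibitem{St} Staudacher, M., Combinatorial solution of the two-matrix model. Phys. Lett. B {\bf 305} (1993), 332--338.

\end{thebibliography}
\end{document}
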